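# A square-root lower bound for the dimension spanned by p-adic Hurwitz zeta values and p-adic L-values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bel bounded from below the dimension of the space spanned by 1 and the first $A$ twisted $p$-adic Hurwitz zeta values at a rational point $x$. For fixed $x$ his bound stays bounded as $A\to\infty$. The best later bounds of this kind, due to Sprang and Lai, have order $\log A$. We prove a bound of order $\sqrt{A/\log A}$, with an explicit constant, for Bel's values, for $p$-adic Hurwitz zeta values and for Kubota–Leopoldt $L$-values, over number fields. We also prove a version that is uniform in $A$, $p$ and $x$.

## 1. Introduction

### 1.1 Notation

Let $p$ be a prime, $\log_p$ the Iwasawa logarithm, and $B_m$ the Bernoulli numbers, with $B_1=-1/2$. For $y\in\mathbb Q_p$ with $|y|_p>1$ and integers $s\ge2$, put

$$Z(1,y)=-\log_p y+\sum_{m\ge1}\frac{(-1)^mB_m}{m\,y^m},\qquad Z(s,y)=\frac1{s-1}\sum_{m\ge0}\binom{1-s}{m}B_m\,y^{1-s-m}.$$

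For $s\ge2$ we have $Z(s,y)=\omega(y)^{1-s}\zeta_p(s,y)$, where $\zeta_p(s,y)$ is the $p$-adic Hurwitz zeta function and $\omega$ is the Teichmüller character, extended by $\omega(p)=p$. The number $Z(1,y)$ is the constant term of $\zeta_p(s,y)$ at $s=1$.

For a root of unity $z\in\mathbb C_p$ of order $e\ge1$, and $x\in\mathbb Q$ with $|x|_p>1$, put

$$T(s,x;z)=e^{-s}\sum_{j=0}^{e-1}z^j\,Z\Big(s,\frac{x+j}{e}\Big)\qquad(s\ge1).$$

This is the $p$-adic analogue of $\sum_{t\ge0}z^t(t+x)^{-s}$.

Let $K\subset\mathbb C_p$ be a number field containing $z$, and let $K_p$ be its closure. Let $b$ be the denominator of $x$, and let $R=|x|_p$. The letter $\ell$ always denotes a prime. Put

$$d=\frac{[K:\mathbb Q]}{[K_p:\mathbb Q_p]},\qquad \rho=\log R+\frac{\log p}{p-1},\qquad \eta=\frac\rho d,\qquad h=\log b+\sum_{\ell\mid b}\frac{\log \ell}{\ell-1}.\tag{1}$$

Note that $h\ge\rho\ge2\log2$. Write $H_A=1+\frac12+\dots+\frac1A$. We study

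$$\delta(A)=\dim_K\operatorname{Span}_K\{1,T(1,x;z),\dots,T(A,x;z)\}.$$

### 1.2 Previous results

Bel [Be1, Théorème 1] takes $e\ge2$ and $K=\mathbb Q(z,\mu_{p-1})$. His numbers $\tilde T_p(s,x)$, with $\xi=z^{-1}$, equal $T(s,x;z)$ up to factors in $K^\times$. His theorem states that

$$\delta(A)\ge\frac1d\cdot\frac{A\log R}{h+A+(A-1)\log2}.\tag{2}$$

For every $A$, the right side is less than $\eta/(1+\log 2)$. Later work goes in two directions.

**Large $|x|_p$.** Bel's method was extended in [Be2] and by Hirose, Kawashima and Sato [HKS]. For $x=p^{-m}$, Kawashima and Poëls [KP1] proved that $1,\zeta_p(2,x),\dots,\zeta_p(A,x)$ are linearly independent over $\mathbb Q$ once $\rho$ exceeds an explicit quantity asymptotic to $2A\log A$. They treat the odd values in [KP2].

**Fixed data and $A\to\infty$.** Sprang [Sp] proved dimension bounds of order $\log A$ for $p$-adic Hurwitz zeta values and $p$-adic $L$-values. For the $p$-adic zeta values $\zeta_p(s)$ with $s\le A$, the best dimension bound I know of is Lai's $\frac{1.119}{1+\log 2}\log A$ [La]. Lai and Sprang [LS] proved that $\gg_p\sqrt{A/\log A}$ of these values are irrational, but that count does not give a growing bound for the dimension.

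For the real odd zeta values, Fischler [Fi] proved the dimension bound $0.21\sqrt{A/\log A}$. A recent improvement of the count of irrational values is in [FLSZ]. To my knowledge, no $p$-adic counterpart of Fischler's theorem was known.

### 1.3 New results

**Theorem 1.** For all $p,x,z,K$ as in §1.1,

$$\delta(A)\ge\big(\sqrt{2\eta}-o(1)\big)\sqrt{\frac A{\log A}}\qquad(A\to\infty).$$

The next bound, like (2), is explicit in all parameters.

**Theorem 2.** Put $\lambda=A/(h+H_A)$. If $\lambda\ge8$, then

$$\delta(A)\ge\max\left\{\frac14\sqrt{\eta\lambda},\ \ \frac\eta8\sqrt{\frac\lambda{\log\lambda}}\right\}.$$

The second term is at least $\frac15\sqrt{\lambda/\log\lambda}$ times Bel's bound. So Theorem 2 improves (2) by an unbounded factor whenever $h=o(A)$.

For example, take $K=\mathbb Q$, $x=p^{-m}$ and $A$ large. In the range $\log A\le\rho\le A/10$ we get $\delta(A)\gg\sqrt{A\rho/\log(A/\rho)}$, whereas the right side of (2) has order $\rho$. For $\rho\ge A/10$, the right side of (2) already has the optimal order $A$. We do not improve the thresholds of [KP1, KP2] for the independence of *all* the values.

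Theorem 1 is the case $r=1$ of the following statement.

**Theorem 3.** Let $x_1,\dots,x_r\in\mathbb Q$ be pairwise incongruent modulo $\mathbb Z$, with $|x_q|_p=R>1$ for all $q$. Let $c_1,\dots,c_r\in K^\times$, and put

$$\Theta_s=\sum_{q=1}^rc_q\,T(s,x_q;z).$$

Then, with $\eta$ as in (1), as $A\to\infty$,

$$\dim_K\operatorname{Span}_K\{1,\Theta_1,\dots,\Theta_A\}\ge\left(\sqrt{\frac{(r+1)\,\eta}{r(2r-1)}}-o(1)\right)\sqrt{\frac A{\log A}}.$$

Write $\zeta_p(s)=L_p(s,\omega^{1-s})$, where $L_p$ is the Kubota–Leopoldt $L$-function. Some authors include an extra Euler factor. It is rational and does not affect the statements.

**Corollary 4.** The following hold as $A\to\infty$.

1. If $x\in\mathbb Q$, $|x|_p>1$ and $\omega(x)\in K$, then the $K$-span of $1,\zeta_p(2,x),\dots,\zeta_p(A,x)$ has dimension at least $(\sqrt{2\eta}-o(1))\sqrt{A/\log A}$.

2. Let $\chi$ be a primitive Dirichlet character with values in $K$. Let $b$ be the least common multiple of its conductor and $p$ (of its conductor and $4$ if $p=2$), and let $R=|b|_p^{-1}$. Then the $K$-span of $1$ and the $L_p(s,\chi\omega^{1-s})$, $2\le s\le A$, has dimension at least
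$$\Big(\sqrt{\eta/(2\varphi(b))}-o(1)\Big)\sqrt{A/\log A},$$
where $\varphi$ is Euler's function.

3. For every prime $p$ and odd $A$,
$$\dim_{\mathbb Q}\operatorname{Span}_{\mathbb Q}\{1,\zeta_p(3),\zeta_p(5),\dots,\zeta_p(A)\}\ge\left(\frac p{p-1}\sqrt{\frac{\log p}{2p-3}}-o(1)\right)\sqrt{\frac A{\log A}}.$$
For $p=2$ the constant is $2\sqrt{\log2}=1.665\ldots$

### 1.4 Method

Up to sign, the $\Theta_s$ are the Taylor coefficients of a function $\Phi$ that is analytic on a $p$-adic disc of radius $R>1$ and satisfies a first-order difference equation. If they span a space of dimension $\delta$ together with $1$, then the jets of $\Phi$ at the nonnegative integers split into $\delta$ components defined over $K$.

From the jets at $0,\dots,n-1$ we build a determinant of size at most $An$. A zero estimate shows that about $An/\delta$ of its columns can be made into jets of analytic functions while the determinant remains nonzero. These columns give a $p$-adic saving of order $(An/\delta)^2$ in the logarithm of the determinant. The total cost at all places has order $An^2\log A$. The product formula then gives $\delta^2\gg A/\log A$.

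Several ideas come from earlier work.

- Interpolation determinants are due to Laurent [Lau].
- Using many derivatives, with denominators of size $A^{O(n)}$ instead of $\exp(An)$, is an idea of Fischler [Fi].
- Cancelling the poles of partial sums against the zeros of a Pochhammer symbol occurs in Rivoal's approximants, as used in [Be1].
- The zero estimate is a difference analogue of Shidlovsky's lemma. The non-vanishing argument of [FLSZ, §5] also rests on a difference equation having no rational solution.

Apart from standard properties of $p$-adic zeta functions, the proofs use only the product formula and the prime number theorem.

## 2. The difference equation

In §§2–5 we work in the setting of Theorem 3. We let $b$ be the least common denominator of the $x_q$ and use the notation (1). We fix $A$ and put

$$\delta=\dim_K\operatorname{Span}_K\{1,\Theta_1,\dots,\Theta_A\}.$$

In terms of the Volkenborn integral,

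$$Z(1,y)=-\int_{\mathbb Z_p}\log_p(y+t)\,dt,\qquad Z(s,y)=\frac1{s-1}\int_{\mathbb Z_p}(y+t)^{1-s}\,dt\quad(s\ge2).$$

Thus $-Z(1,y)$ is the derivative of Diamond's log gamma function. We use the standard identities ([Di]; [Co, §§11.2, 11.5])

$$Z(1,y)-Z(1,y+1)=\frac1y,\qquad Z(1,y+w)=\sum_{s\ge1}Z(s,y)(-w)^{s-1}\quad(|w|_p<|y|_p).\tag{3}$$

Since $|B_m|_p\le p$, we also have $|Z(s,y)|_p\le ps\,|y|_p^{1-s}$ for $s\ge2$. Hence there is a constant $C$ such that

$$|\Theta_{m+1}|_p\le C(m+1)R^{-m}\qquad(m\ge0).\tag{4}$$

Define

$$\Phi(w)=\sum_{s\ge1}\Theta_s(-w)^{s-1}\quad(|w|_p<R),\qquad g(w)=\sum_{q=1}^r\frac{c_q}{w+x_q}.$$

By the second identity in (3),

$$\Phi(w)=\frac1e\sum_{q=1}^rc_q\sum_{j=0}^{e-1}z^jZ\Big(1,\frac{w+x_q+j}e\Big).$$

The first identity in (3) then gives, by telescoping,

$$\Phi(w)-z\,\Phi(w+1)=g(w).\tag{5}$$

Let $\mathcal F=\prod_{j\ge0}K[[\varepsilon]]$. We think of $F=(F_j)_{j\ge0}$ as a formal function whose expansion at $w=j$ is $F_j$. The operators $\partial=d/d\varepsilon$ and $\tau$, where $(\tau F)_j=F_{j+1}$, act on $\mathcal F$ and commute. Put $\Delta=\tau-1$.

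A rational function $Q\in K(w)$ with no pole in $\mathbb Z_{\ge0}$ is identified with $(Q(j+\varepsilon))_j$. In the same way, $\Phi$ is an element of $\prod_{j\ge0}\mathbb C_p[[\varepsilon]]$.

Choose a $K$-basis $\theta_1=1,\theta_2,\dots,\theta_\delta$ of the span of $1,\Theta_1,\dots,\Theta_A$. There are polynomials $\Phi_l\in K[\varepsilon]$ with

$$\Phi(\varepsilon)\equiv\sum_{l=1}^\delta\theta_l\Phi_l(\varepsilon)\pmod{\varepsilon^A}.$$

Define $f_1,\dots,f_\delta\in\mathcal F$ by

$$(f_1)_j=z^{-j}\Big(\Phi_1(\varepsilon)-\sum_{0\le t<j}z^tg(t+\varepsilon)\Big),\qquad (f_l)_j=z^{-j}\Phi_l(\varepsilon)\quad(l\ge2).\tag{6}$$

Then

$$f_1-z\tau f_1=g,\qquad f_l-z\tau f_l=0\quad(l\ge2).\tag{7}$$

By (5) and induction on $j$,

$$\Phi(j+\varepsilon)\equiv\sum_{l=1}^\delta\theta_l\,(f_l)_j\pmod{\varepsilon^A}\qquad(j\ge0).\tag{8}$$

## 3. A zero estimate

**Lemma 5.** Let $a,a',n,D,k_0$ be positive integers with $rn\le D<k_0$. For $1\le l\le\delta$ and $0\le i<a'$, let $P_{l,i}\in K[w]$ have degree at most $D$ and vanish at all the points

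$$\mu-x_q\qquad(1\le\mu\le n,\ 1\le q\le r).$$

Assume that the $P_{1,i}$ are not all zero. Let $S\in K[w]$ have degree less than $k_0$, and put

$$F=S+\sum_{l,i}\partial^i(P_{l,i}f_l).$$

If $F_j\equiv0\pmod{\varepsilon^a}$ for $0\le j<n$, then

$$an\le k_0+\delta a'(D-rn)+\delta a'(a+r\delta a'+ra').$$

**Proof.**

*Step 1: a determinant.* In the ring of differential operators $K[w,\partial]$, write

$$\sum_i\partial^i\circ P_{l,i}=\sum_{i<a'}Q_{l,i}(w)\,\partial^i,\qquad\deg Q_{l,i}\le D.$$

For $l=1$ this operator is nonzero, since its leading coefficient is the last nonzero $P_{1,i}$.

Choose a basis $Q_1,\dots,Q_m$ of the $K$-span of all the $Q_{l,i}$, with pairwise distinct degrees. Then $1\le m\le\delta a'$, and

$$\sum_i\partial^i\circ P_{l,i}=\sum_{\beta=1}^mQ_\beta(w)\,L_{\beta,l}\tag{9}$$

with $L_{\beta,l}\in K[\partial]$ of order less than $a'$. The matrix expressing the $Q_{l,i}$ in the chosen basis has rank $m$. So the $m$ vectors $(L_{\beta,1},\dots,L_{\beta,\delta})$ are linearly independent over $K$. Also, $L_{\beta,1}\ne0$ for some $\beta$.

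Put $y_\beta=\sum_lL_{\beta,l}f_l\in\mathcal F$ and $g_\beta=L_{\beta,1}g\in K(w)$. Then $F=S+\sum_\beta Q_\beta y_\beta$, and (7) gives $y_\beta-z\tau y_\beta=g_\beta$. Therefore, for $t\ge0$,

$$z^t\tau^tF=\sum_\beta Q_\beta(w+t)\,y_\beta+S_t(w),\tag{10}$$

where

$$S_t(w)=z^tS(w+t)-\sum_\beta Q_\beta(w+t)\sum_{0\le t'<t}z^{t'}g_\beta(w+t').$$

Consider the determinant of size $m+1$

$$\mathcal C(w)=\det\big(Q_1(w+t),\dots,Q_m(w+t),S_t(w)\big)_{0\le t\le m}\in K(w).$$

*Step 2: $\mathcal C\neq0$.* First,

$$\det\big(Q_\beta(w+t)\big)_{0\le t<m,\ 1\le\beta\le m}\ne0.\tag{11}$$

Indeed, this determinant equals $\det(\Delta^tQ_\beta)$, whose leading coefficient is a nonzero multiple of the Vandermonde determinant of the distinct integers $\deg Q_\beta$.

Suppose that $\mathcal C=0$. By (11), there are $Y_1,\dots,Y_m\in K(w)$ with

$$S_t(w)+\sum_\beta Q_\beta(w+t)Y_\beta(w)=0\qquad(0\le t\le m).\tag{12}$$

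The definition of $S_t$ gives

$$zS_t(w+1)=S_{t+1}(w)+\sum_\beta Q_\beta(w+t+1)g_\beta(w).$$

Take $z$ times equation $t$ of (12) at $w+1$, and subtract equation $t+1$ at $w$. We get

$$\sum_\beta Q_\beta(w+t+1)\big(g_\beta(w)+zY_\beta(w+1)-Y_\beta(w)\big)=0\qquad(0\le t<m).$$

By (11), $Y_\beta(w)-zY_\beta(w+1)=g_\beta(w)$ for every $\beta$.

Choose $\beta$ with $L_{\beta,1}\ne0$. Since the $x_q$ are incongruent modulo $\mathbb Z$, the function $g_\beta$ has exactly one pole in $-x_1+\mathbb Z$. So $Y_\beta$ has a pole in this class. Let $w_-$ and $w_+$ be its smallest and largest poles there. Then $Y_\beta(w)-zY_\beta(w+1)$ has poles at the two distinct points $w_--1$ and $w_+$. This is a contradiction, so $\mathcal C\ne0$.

*Step 3: degree.* Each $g_\beta$ vanishes at infinity. Its poles lie among the $-x_q$ and have order at most $a'$. Hence $S_t$ has degree at most $k_0$ as a rational function, and

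$$\mathcal C(w)\prod_{q=1}^r\prod_{t=0}^{m-1}(w+t+x_q)^{a'}$$

is a nonzero polynomial of degree at most $mD+k_0+rma'$.

*Step 4: zeros at integers.* Let $0\le j<n-m$, and expand the matrix at $w=j+\varepsilon$. For each $\beta$, add $(y_\beta)_j$ times column $\beta$ to the last column. By (10), the last column becomes $(z^tF_{j+t})_{0\le t\le m}$, which is divisible by $\varepsilon^a$. So $\mathcal C$ vanishes to order at least $a$ at $j$.

*Step 5: further zeros.* Let $w_0=\mu-x_q$ with $1\le\mu\le n-m$. All entries of the matrix are regular at $w_0$. Expand them at $w=w_0+\varepsilon$. Consider the $K[[\varepsilon]]$-linear map

$$\pi:K[[\varepsilon]]^{m+1}\to\big(K((\varepsilon))/K[[\varepsilon]]\big)^\delta,\qquad(\alpha_1,\dots,\alpha_{m+1})\mapsto\Big(\sum_{\beta=1}^m\alpha_\beta\,L_{\beta,l}(\varepsilon^{-1})\Big)_{1\le l\le\delta}.$$

For $0\le t\le m$, all the $P_{l,i}$ vanish at $w_0+t$. Applying (9) to $\varepsilon^{-1}$, with $w=w_0+t+\varepsilon$, gives

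$$\sum_\beta Q_\beta(w_0+t+\varepsilon)L_{\beta,l}(\varepsilon^{-1})=\sum_i\partial^i\Big(\frac{P_{l,i}(w_0+t+\varepsilon)}\varepsilon\Big)\in K[[\varepsilon]].$$

So every row of the matrix lies in $\ker\pi$.

On the other hand, $\pi$ is injective on $K^m\times\{0\}$. This holds because $L\mapsto L(\varepsilon^{-1})$ is injective from $K[\partial]$ to $K((\varepsilon))/K[[\varepsilon]]$, and the vectors $(L_{\beta,l})_l$ are independent.

The quotient of $K[[\varepsilon]]^{m+1}$ by the module generated by the rows therefore has $K$-dimension at least $m$. By the Smith normal form, this dimension is the order of $\mathcal C$ at $w_0$.

*Step 6: counting.* The points in Steps 4 and 5 are all distinct. Comparing with Step 3 gives

$$(a+rm)(n-m)\le mD+k_0+rma'.$$

This inequality is also true, trivially, when $n\le m$. It rearranges to

$$an\le k_0+m(D-rn)+m(a+rm+ra').$$

Since $m\le\delta a'$, the lemma follows. ∎

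## 4. Denominators

Let $d_m=\operatorname{lcm}(1,\dots,m)$, with $d_0=1$. Put

$$E(m)=\gcd(m!,\,d_m^A).$$

For every prime $\ell$ we have $|E(m)|_\ell^{-1}\le(m+1)^A$.

**Lemma 6.**

1. Let $Q\in\mathbb Q_\ell[w]$ have degree at most $m$ and satisfy $Q(\mathbb Z_\ell)\subset\mathbb Z_\ell$. Let $\tilde Q$ be either $Q$, or $Q/(w-w_0)$ for a zero $w_0\in\mathbb Z_\ell$ of $Q$. Then $E(m)\,\tilde Q^{(i)}(\mathbb Z_\ell)\subset\mathbb Z_\ell$ for $0\le i<A$.
2. For fixed $A$, $\log E(m)\le H_Am+o(m)$ as $m\to\infty$.

**Proof.** (1) For any $w_0\in\mathbb Z_\ell$ we have

$$Q=\sum_{\mu\le m}\alpha_\mu\binom{w-w_0}\mu,\qquad\alpha_\mu=\Delta^\mu Q(w_0)\in\mathbb Z_\ell.$$

So $m!\,\tilde Q\in\mathbb Z_\ell[w]$, and $m!$ clears the denominators in question.

Moreover,

$$Q'=\sum_{\mu=1}^m\frac{(-1)^{\mu-1}}\mu\Delta^\mu Q,\qquad\text{and}\qquad\frac Q{w-w_0}=\sum_{\mu=1}^m\frac{\alpha_\mu}\mu\binom{w-w_0-1}{\mu-1}\quad\text{if }Q(w_0)=0.$$

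Each of these two operations, followed by multiplication by $d_m$, preserves the property of mapping $\mathbb Z_\ell$ into $\mathbb Z_\ell$. At most $A$ operations are needed to obtain $\tilde Q^{(i)}$. So $d_m^A$ also clears the denominators, and hence so does $E(m)$.

(2) The primes $\ell\le\sqrt m$ contribute at most $A\sqrt m\log m$ to $\log E(m)$. A prime $\ell>\sqrt m$ occurs in $E(m)$ with exponent

$$\min(\lfloor m/\ell\rfloor,A)=\#\{1\le s\le A:\ \ell\le m/s\}.$$

These primes contribute at most $\sum_{s\le A}\sum_{\ell\le m/s}\log\ell$. By the prime number theorem, this is $H_Am+o(m)$. ∎

## 5. The main inequality

**Proposition 7.** Let $a,a'$ be positive integers with $a+a'\le A+1$. Let $\kappa,\kappa_0>0$ be real, and put $\sigma=r+\kappa/a'$. Assume that

$$\sigma<\kappa_0,\qquad\kappa_0+\delta\kappa\le a.$$

Then

$$\eta\Big(\kappa\kappa_0+\frac{r+1}{2r}\kappa^2\Big)\le H_A\Big(\kappa\sigma+a\sigma-\frac a2\Big)+a\Big(\sigma h+\frac{\log2}2\Big)+\frac{\kappa_0^2}2\Big(H_A+\frac32-\log\kappa_0\Big).\tag{13}$$

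The proof occupies this section. By continuity in $\kappa$, we may assume that $\kappa_0+\delta\kappa<a$. We let $n\to\infty$. Implied constants may depend on all the fixed data, including $A$ and the $\Phi_l$, but not on $n$.

### 5.1 A nonzero determinant

Put

$$n'=\Big\lfloor\frac{\kappa n}{ra'}\Big\rfloor,\qquad k=ra'n',\qquad k_0=\lfloor\kappa_0n\rfloor,\qquad M=n+n',\qquad D=rM+r-1.$$

Then $k=\kappa n+O(1)$ and $D=\sigma n+O(1)$. For large $n$ we have $rn\le D<k_0<an$. Define

$$W(w)=\prod_{q=1}^r\binom{w+x_q-1}M=\frac1{M!^r}\prod_{q=1}^r\prod_{\mu=1}^M(w+x_q-\mu),$$

$$P_{u,v}(w)=(w+v)^u\,W(w+v)\qquad(0\le u<r,\ 0\le v<n').$$

The polynomial $P_{u,v}$ has degree at most $D$, and

$$P_{u,v}(\mu-x_q)=0\qquad(1-v\le\mu\le n,\ 1\le q\le r).\tag{14}$$

The $P_{u,v}$ are linearly independent over $K$. Indeed, suppose that $\sum_vC_v(w)W(w+v)=0$ with $\deg C_v<r$, and let $v_0$ be the least index with $C_{v_0}\ne0$. At the $r$ points $w=-v_0-x_q$, every $W(w+v)$ with $v>v_0$ vanishes, while $W(w+v_0)$ does not. So $C_{v_0}$ has $r$ zeros, a contradiction.

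Define $J:\mathcal F\to K^{an}$ by

$$J(F)=\Big(\partial^i\big((z\tau-1)^jF\big)_0\Big|_{\varepsilon=0}\Big)_{0\le i<a,\ 0\le j<n}.$$

We use the same formula over $\mathbb C_p$. By triangularity, $J(F)=0$ if and only if $F_j\equiv0\pmod{\varepsilon^a}$ for all $j<n$.

We consider three kinds of column vectors. Here $P$ runs over the $P_{u,v}$, and $0\le i'<a'$.

- The $k_0$ *polynomial columns* are $X_\mu=J\big(\binom w\mu\big)$, for $0\le\mu<k_0$.
- The $k$ *main columns* are $J\big(\partial^{i'}(Pf_1)\big)$.
- The $(\delta-1)k$ *auxiliary columns* are $J\big(\partial^{i'}(Pf_l)\big)$, for $2\le l\le\delta$.

The polynomial columns are independent, because $k_0<an$. Let $U$ be the span of the polynomial and auxiliary columns. Select $k_1\le(\delta-1)k$ auxiliary columns that complete the polynomial columns to a basis of $U$.

For large $n$, the main columns are independent modulo $U$. Otherwise, since the $P_{u,v}$ are independent, we would obtain an $F$ as in Lemma 5. That lemma would give

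$$an\le k_0+\delta a'(rn'+r-1)+O(1)=(\kappa_0+\delta\kappa)n+O(1),$$

which is false for large $n$.

So the matrix formed by the polynomial, main and selected auxiliary columns has full column rank $N=k_0+k+k_1\le an$. Fix a nonzero $N\times N$ minor $\Lambda\in K^\times$.

We record the entries. For $1\le\mu\le n$, put

$$P^{[\mu,q]}(w)=\frac{P(w)}{w+x_q-\mu}.$$

This is a polynomial by (14). By (6), the entry of $J(\partial^{i'}(Pf_l))$ in row $(i,j)$ is the derivative of order $i+i'\le A-1$, at $\varepsilon=0$, of

$$(\Delta^jP)(\varepsilon)\,\Phi_l(\varepsilon)\qquad\text{if }l\ge2,\tag{15}$$

$$(\Delta^jP)(\varepsilon)\,\Phi_1(\varepsilon)-\sum_{0\le t'<t\le j}\ \sum_{q=1}^r(-1)^{j-t}\binom jtz^{t'}c_q\,P^{[t-t',q]}(t+\varepsilon)\qquad\text{if }l=1.\tag{16}$$

The entries of $X_\mu$ are $\mathbb Z[z]$-linear combinations of values at integers of derivatives of $\binom w\mu$ of order less than $A$. By Lemma 6, $E(\mu)X_\mu$ has algebraic integer entries. In particular, at every finite place the entries of $X_\mu$ have absolute value at most $(\mu+1)^A$. This holds for every $\mu\ge0$.

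Fix a positive integer $C_0$ such that the $C_0c_q$ and the coefficients of the $C_0\Phi_l$ are algebraic integers.

For a place $\mathfrak v$ of $K$, let $|\cdot|_{\mathfrak v}$ extend the usual real or $\ell$-adic absolute value on $\mathbb Q$. Put $n_{\mathfrak v}=[K_{\mathfrak v}:\mathbb Q_{\mathfrak v}]/[K:\mathbb Q]$. These weights sum to $1$ above each place of $\mathbb Q$, and the product formula reads

$$\sum_{\mathfrak v}n_{\mathfrak v}\log|\Lambda|_{\mathfrak v}=0.\tag{17}$$

The place $\mathfrak p$ given by the inclusion $K\subset\mathbb C_p$ has weight $1/d$.

### 5.2 Primes not dividing $b$

Let $\ell\nmid b$. Then $x_q\in\mathbb Z_\ell$, so $P$ maps $\mathbb Z_\ell$ into $\mathbb Z_\ell$. The same is true of $\Delta^jP$, which has degree at most $D-j$.

By Lemma 6 and (15), an auxiliary entry in row $(i,j)$ becomes integral above $\ell$ after multiplication by $C_0E(D-j)$. By Lemma 6 and (16), a main entry becomes integral above $\ell$ after multiplication by $C_0E(D)$.

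Hence $\Lambda$ becomes integral above every $\ell\nmid b$ after multiplication by the positive integer

$$C_0^N\,E(D)^k\prod_{j<n}E(D-j)^a\prod_{\mu<k_0}E(\mu).$$

By Lemma 6(2),

$$\sum_{\ell\nmid b}\ \sum_{\mathfrak v\mid\ell}n_{\mathfrak v}\log|\Lambda|_{\mathfrak v}\le H_A\Big(\kappa\sigma+a\sigma-\frac a2+\frac{\kappa_0^2}2\Big)n^2+o(n^2).\tag{18}$$

### 5.3 Primes dividing $b$

For $\ell\mid b$, put

$$h_\ell=\log|b|_\ell^{-1}+\frac{\log\ell}{\ell-1}.$$

Then $\sum_{\ell\mid b}h_\ell=h$ and $h_p=\rho$.

Multiplication by $(b^MM!)^r$ sends $P$ and all the $P^{[\mu,q]}$ into $\mathbb Z[w]$. Also, $|b^MM!|_\ell^{-r}\le\exp(Dh_\ell)$. So at a place $\mathfrak v\mid\ell$, all main and auxiliary entries are $O(\exp(Dh_\ell))$.

There are $k+k_1\le an$ such columns, and the polynomial columns have entries at most $k_0^A$. Therefore

$$\log|\Lambda|_{\mathfrak v}\le a\sigma h_\ell\,n^2+o(n^2)\qquad(\mathfrak v\mid\ell,\ \ell\mid b).\tag{19}$$

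### 5.4 Archimedean places

Fix an integer $c\ge1+\max_q|x_q|$. Let $t\in[0,M]$ be an integer, and let $\varepsilon\in\mathbb C$ satisfy $|\varepsilon|\le1$. Then

$$\prod_{\mu=1}^M|t+\varepsilon+x_q-\mu|\le\prod_{\mu=1}^M(|t-\mu|+c)\le(t+c)!\,(M-t+c)!\le(M+2c)!\le M!\,n^{O(1)}.$$

The bound remains true if a factor on the left is omitted, because each $|t-\mu|+c$ is at least $1$.

By Cauchy's estimates, the derivatives of order less than $A$ of $P$ and $P^{[\mu,q]}$ at $0,\dots,n-1$ are bounded by $n^{O(1)}$. By (15) and (16), the main and auxiliary entries in row $(i,j)$ are bounded by $2^jn^{O(1)}$.

A unitriangular column operation replaces the polynomial columns by the $J(w^\mu/\mu!)$, $\mu<k_0$, without changing $\Lambda$. The entry of $J(w^\mu/\mu!)$ in row $(i,j)$ is bounded by $A!\,2^jn^\mu/\mu!$. Moreover,

$$\sum_{\mu<k_0}\log\frac{n^\mu}{\mu!}\le\sum_{1\le\mu<k_0}\mu\Big(1-\log\frac\mu n\Big)=\frac{\kappa_0^2}2\Big(\frac32-\log\kappa_0\Big)n^2+o(n^2).$$

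The product of the row factors $2^j$ is at most $2^{an^2/2}$, and $\log N!=o(n^2)$. Hence

$$\log|\Lambda|_{\mathfrak v}\le\Big(\frac{a\log2}2+\frac{\kappa_0^2}2\Big(\frac32-\log\kappa_0\Big)\Big)n^2+o(n^2)\qquad(\mathfrak v\mid\infty).\tag{20}$$

### 5.5 The saving at $\mathfrak p$

We now work over $\mathbb C_p$ and improve (19) at the place $\mathfrak p$.

*Making the main columns analytic.* To the main column $J(\partial^{i'}(Pf_1))$, add $\sum_{l\ge2}\theta_lJ(\partial^{i'}(Pf_l))$. This vector lies in $U\otimes_K\mathbb C_p$, which is spanned by the polynomial and selected auxiliary columns. So $\Lambda$ does not change. By (8) and $i+i'\le A-1$, the new column is $J(\partial^{i'}(P\Phi))$.

Put $G_u(w)=w^uW(w)\Phi(w)$. Iterating (5) gives

$$P_{u,v}(w)\Phi(w)=z^vG_u(w+v)+P_{u,v}(w)\sum_{0\le t<v}z^tg(w+t).$$

By (14), the last term is a polynomial, and its degree is less than $k_0$. We remove it using the polynomial columns. The main columns are now

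$$z^v\,J\big(G_u^{(i')}(w+v)\big).$$

*Expanding them.* The coefficient of $w^m$ in $w^uW(w)$ has absolute value at most

$$R^{u+rM-m}\,|M!|_p^{-r}\le R^{-m}\exp(D\rho).$$

By (4), the coefficient of $w^m$ in $G_u$ has absolute value at most $C(m+1)R^{-m}\exp(D\rho)$. This bound is nonincreasing in $m$, since $R\ge2$.

Each monomial $w^m$ is an integer combination of the polynomials $\mu!\binom w\mu$ with $\mu\le m$. Hence

$$G_u(w)=\sum_{m\ge0}\gamma_{u,m}\binom wm,\qquad\Big|\frac{\gamma_{u,m}}{m!}\Big|_p\le C(m+1)R^{-m}\exp(D\rho).$$

This series converges in the Gauss norm on the closed unit disc, so it may be differentiated term by term. Legendre's formula gives $|m!|_p\le p(m+1)p^{-m/(p-1)}$. Therefore

$$|\gamma_{u,m}|_p\le Cp\,(m+1)^2\exp\big((D-m)\rho\big).\tag{21}$$

Now use $\binom{w+y}m=\sum_{\mu+\nu=m}\binom w\mu\binom y\nu$, and differentiate $i'$ times with respect to $y$ at $y=v$. We obtain

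$$J\big(G_u^{(i')}(w+v)\big)=\sum_{\nu\ge0}\alpha_{\nu,i',v}\,V_{u,\nu},$$

where

$$V_{u,\nu}=\sum_{\mu\ge0}\gamma_{u,\mu+\nu}\,X_\mu,\qquad\alpha_{\nu,i',v}=\frac{d^{i'}}{dy^{i'}}\binom y\nu\Big|_{y=v}.$$

By Lemma 6, $|\alpha_{\nu,i',v}|_p\le(\nu+1)^A$.

*Expanding the determinant.* Expand $\Lambda$ by multilinearity in its $k$ main columns, first in terms of the $V_{u,\nu}$. A term with a repeated pair $(u,\nu)$ vanishes. For each of the $r$ values of $u$ there are $k/r$ main columns. So the indices $\nu_1,\dots,\nu_k$ of a nonzero term satisfy

$$\sum_{t=1}^k\nu_t\ge\frac{k^2}{2r}-\frac k2.$$

In each remaining term, expand the $V_{u,\nu}$ in terms of the $X_\mu$. The matrix already contains $X_0,\dots,X_{k_0-1}$. So the indices $\mu_1,\dots,\mu_k$ of a nonzero term are distinct and at least $k_0$, and

$$\sum_{t=1}^k\mu_t\ge kk_0+\frac{k(k-1)}2.$$

We now use (21), the bounds for $X_\mu$ and $\alpha_{\nu,i',v}$, and the bound of §5.3 for the auxiliary columns. They show that each term has absolute value at most

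$$\exp\big((k+k_1)D\rho+O(n\log n)\big)\prod_{t=1}^k(\mu_t+\nu_t+1)^{2A+2}\exp\big(-\rho(\mu_t+\nu_t)\big).$$

For fixed $n$ these bounds tend to $0$ as the indices grow, which justifies the expansions.

Fix $\rho'$ with $0<\rho'<\rho$. Then $(m+1)^{2A+2}\exp(-\rho m)=O(\exp(-\rho'm))$ for $m\ge0$. The ultrametric inequality gives

$$\log|\Lambda|_{\mathfrak p}\le\Big(a\sigma h_p-\rho'\Big(\kappa\kappa_0+\frac{r+1}{2r}\kappa^2\Big)\Big)n^2+o(n^2).\tag{22}$$

### 5.6 Conclusion

Insert (18), (20) and (22) into (17), together with (19) at the places $\mathfrak v\ne\mathfrak p$ dividing $b$. Recall that $n_{\mathfrak p}=1/d$. Divide by $n^2$, let $n\to\infty$, and then let $\rho'\to\rho$. The result is (13). ∎

## 6. Proofs of the results

### Theorems 1 and 3

Suppose that $c>0$ and that $\delta\le c\sqrt{A/\log A}$ for infinitely many $A$. For these $A$, take

$$a'=\lceil A^{3/4}\rceil,\qquad a=A+1-a',\qquad\kappa_0=r+1,\qquad\kappa=\frac{a-r-1}{c\sqrt{A/\log A}}.$$

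Then $a\sim A$, $\kappa\sim c^{-1}\sqrt{A\log A}$ and $\sigma\to r$. The hypotheses of Proposition 7 hold for large $A$.

Divide (13) by $A\log A$ and let $A\to\infty$. We get

$$\frac{(r+1)\,\eta}{2rc^2}\le r-\frac12,\qquad\text{that is,}\qquad c^2\ge\frac{(r+1)\,\eta}{r(2r-1)}.$$

This proves Theorem 3. Theorem 1 is the case $r=1$, $c_1=1$. ∎

### Theorem 2

Here $r=1$. Put $h'=h+H_A$, so that $A=\lambda h'$. Since $\lambda\ge8$ and $h\ge2\log2$, we have $A>19$. Then $H_A>3$, and so $A>35$.

Take $a=a'=\lceil A/2\rceil\ge16$ and $\kappa=a/(2\delta)$. Then $\kappa\le a/2$ and $\sigma\le3/2$. Every $\kappa_0\in[2,a/2]$ is admissible in Proposition 7. Using $\frac12\log2\le\frac h4$ and $H_A\le1+\log A$, we deduce from (13) that

$$\eta(\kappa\kappa_0+\kappa^2)\le\frac74ah'+\frac{\kappa_0^2}2\Big(\frac52+\log\frac A{\kappa_0}\Big).\tag{23}$$

*First bound.* Take $\kappa_0=2$. The last term of (23) is at most $5+2H_A\le4h'\le ah'/4$. So $\eta\kappa^2\le2ah'$, which gives

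$$\delta^2\ge\frac{\eta a}{8h'}\ge\frac{\eta\lambda}{16}.$$

*Second bound.* Take

$$\kappa_0=\frac A{\sqrt{\lambda\log\lambda}}=h'\sqrt{\frac\lambda{\log\lambda}}.$$

This lies in $[2,a/2]$, because $h'>2$ and $\lambda\log\lambda>16$.

For $\lambda\ge8$ we have $5+\log\log\lambda\le3\log\lambda$. So the last term of (23) is

$$\frac{Ah'}{2\log\lambda}\Big(\frac52+\frac12\log(\lambda\log\lambda)\Big)\le Ah'\le2ah'.$$

Thus $\eta\kappa\kappa_0\le4ah'$, which gives $\delta\ge\frac\eta8\sqrt{\lambda/\log\lambda}$. ∎

### Corollary 4

Removing $\Theta_1$ lowers the dimension by at most $1$. Multiplying the $\Theta_s$ by elements of $K^\times$ does not change it. So part 1 follows from Theorem 1 with $z=1$.

For part 2, the standard formula for the Kubota–Leopoldt function [Wa, Theorem 5.11], applied to the character $\chi\omega^{1-s}$, reads

$$L_p(s,\chi\omega^{1-s})=b^{-s}\sum_{\substack{1\le q\le b\\ \gcd(q,b)=1}}\chi(q)\,Z\Big(s,\frac qb\Big)\qquad(s\ge2).$$

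Apply Theorem 3 with $z=1$ and the $r=\varphi(b)$ shifts $q/b$. Then use $\frac{r+1}{r(2r-1)}>\frac1{2r}$.

For part 3, take $K=\mathbb Q$ and $\chi$ trivial. For even $s$ the character $\omega^{1-s}$ is odd, so $\zeta_p(s)=0$. If $p$ is odd, then $r=p-1$ and $\eta=\frac{p\log p}{p-1}$, and Theorem 3 gives the stated constant.

If $p=2$, the Volkenborn identity $\int f(t)\,dt=\frac12\int\big(f(2t)+f(2t+1)\big)\,dt$ gives

$$\zeta_2(s)=4^{-s}\big(Z(s,\tfrac14)+Z(s,\tfrac34)\big)=2^{-s}Z(s,\tfrac12).$$

Theorem 1 with $x=\frac12$, $z=1$ and $\eta=2\log2$ then gives the constant $2\sqrt{\log2}$. ∎
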